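\documentclass[11pt]{amsart}
\usepackage[a4paper,centering,left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{problem}[proposition]{Problem}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
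\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gap}{gap}

\begin{document}
\title[Expansion over function fields]{Trace estimates and expansion for linear groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The super-strong approximation problem asks whether the congruence quotients of a Zariski-dense subgroup of an arithmetic group are expanders. In positive characteristic it has been open even for prime moduli. Let $\Gamma$ be a finitely generated Zariski-dense subgroup of $\SL_2$ over a global function field of odd characteristic, with full adjoint trace field. We prove that the quotients of $\Gamma$ modulo \emph{all} nonzero ideals are expanders. For simply connected almost simple groups of any rank, under a mild condition on the characteristic, we prove the same for all prime ideals. This goes beyond results of Bradford, of Longo and Salehi Golsefidy, and of Becker and Breuillard. Our main tools are a form of escape from subvarieties and of dimensional estimates that is valid over rings with zero divisors, and a sum-product estimate for functions of bounded degree.
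\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and main result}
Let $H$ be a finite group generated by a symmetric multiset $S$. We write $\gap(H,S)$ for the difference between the two largest eigenvalues of the operator $\phi\mapsto|S|^{-1}\sum_{s\in S}\phi(s\,\cdot)$ on $\ell^2(H)$. A family of Cayley graphs is a family of \emph{expanders} if its gaps are bounded away from $0$.

Building on Helfgott's product theorem \cite{Hel08}, Bourgain and Gamburd \cite{BG08a} proved that the quotients modulo primes of a Zariski-dense subgroup of $\SL_2(\mathbb{Z})$ are expanders. This phenomenon, called \emph{super-strong approximation}, has since been established in characteristic zero for prime powers \cite{BG08b}, for square-free moduli \cite{BGS10,SGV12}, and, in simple groups, for arbitrary moduli \cite{BV12,HdS21}.

Now let $K$ be a global function field of characteristic $p$. Let $\cO$ be the ring of functions that are regular outside a finite nonempty set $\Sigma$ of places; the basic example is $\F_q[t]$. Let $G\leq\SL_N$ be a simply connected, absolutely almost simple $K$-group with Lie algebra $\fg$, and put $\chi=\tr\circ\Ad$. Let $S\subseteq G(K)\cap\SL_N(\cO)$ be a finite symmetric set containing $e$, and let $\Gamma=\langle S\rangle$. We assume throughout that
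\begin{equation}\label{eq:hyp}
\text{$\Gamma$ is Zariski dense in $G$, and $\chi(\Gamma)$ generates the field $K$.}
\end{equation}
These are the usual hypotheses for strong approximation \cite{Pin00}. For a nonzero ideal $\fa$ of $\cO$, let $\Gamma_\fa$ be the image of $\Gamma$ modulo $\fa$.

\begin{problem}\label{pb:main}
Is $\gap(\Gamma_\fa,S)$ bounded away from $0$ as $\fa$ varies?
\end{problem}

Partial results are of two kinds. The first kind restricts the degrees of the prime factors of $\fa$. Bradford \cite{Bra16} treated subgroups of $\SL_2(\F_p[t])$ modulo certain square-free ideals. Longo and Salehi Golsefidy \cite{LSG22} treated general $G$ over $\F_p(t)$, for square-free $\fa$ whose prime factors have distinct degrees with no small prime divisors. Such conditions ensure that the residue fields have no large subfields.

The second kind allows exceptions. Becker and Breuillard \cite{BB26} show that very few generating pairs of a finite simple group of bounded rank can fail to expand. They point out that their method gives Problem~\ref{pb:main} for primes of prime degree, or for most primes. They record the problem as open, and observe that a new idea is needed to reach all prime ideals \cite[\S1, Remark~(g)]{BB26}.

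We solve the problem for all prime ideals, and in the case of $\SL_2$ for all ideals.

\begin{mainthm}
Assume \eqref{eq:hyp}. There is an $\varepsilon>0$, depending only on $K,\Sigma,G,S$, such that $\gap(\Gamma_\fa,S)\geq\varepsilon$ in each of the following cases.
\begin{enumerate}[(a)]
\item $G=\SL_2$, $p\geq3$, and $\fa$ is any nonzero proper ideal of $\cO$.
\item $G$ is arbitrary, $p\geq5$, $p\nmid r+1$ if $G$ is of type $A_r$, and $\fa$ is any nonzero prime ideal of $\cO$.
\end{enumerate}
\end{mainthm}

To our knowledge, part (a) is new even for the powers of a single prime. Locally constant functions are dense in $L^2$ of a profinite group, and expanders have logarithmic diameter, so we obtain the following.

\begin{corollary}
In case \textup{(a)}, the translation action of $\Gamma$ on its closure in $\prod_\fp\SL_2(\cO_\fp)$ has a spectral gap. So does its action on its closure in each $\SL_2(\cO_\fp)$. The diameter of $\Gamma_\fa$ with respect to $S$ is $O(\log|\cO/\fa|)$.
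\end{corollary}

\subsection{Overview of the article}
By the method of Bourgain and Gamburd, it is enough to show that an approximate subgroup $A$ of $G(\cO/\fa)$ on which the random walk concentrates must be almost as large as the whole group. For composite $\fa$ there is no product theorem to quote. We use instead the strategy of Bajpai, Dona and Helfgott \cite{BDH}, which has roots in \cite{LP11,Hel11}.

That strategy proves \emph{dimensional estimates} only for the few varieties that are needed. One finds a product map with injective derivative outside a locus of small degree. One then leaves this locus by means of a \emph{cookbook}: a single supply of recipes, some of which work whatever the starting point.

Over $\cO/\fa$, a point may lie on the bad locus modulo some divisors of $\fa$ and not modulo others. We therefore ask of a recipe only that it fail modulo a divisor of small degree. In Section~\ref{se:escape} we show that, for every starting point, all but an exponentially small proportion of long words are recipes in this sense. In Section~\ref{se:tori} we use them to carry the estimate for tori of \cite[\S5]{BDH} over to $\SL_2(\cO/\fa)$. It follows that $A$ has essentially $|A|^{1/3}$ traces. As in \cite{Hel08,BG08b,BGS10}, a trace identity then shows that the traces behave like a ring.

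What remains is the difficulty special to positive characteristic: $\cO/\fa$ can have very many large subrings. We do not classify them. In Section~\ref{se:sp} we prove that, if a set of functions of bounded degree is exponentially large and generates $K$, then boundedly many sums and products of its elements almost fill a Riemann--Roch space. This is a set-theoretic relative of Castelnuovo's bound on the genus of a curve. It disposes of all subrings and approximate subrings at once, and in particular of the subfields that obstruct case (b). The proof is completed in Section~\ref{se:gap}.

\subsection{Other groups and moduli}
We do not treat composite moduli in higher rank, where the traces do not give a ring so directly, nor the characteristics excluded above. We make no attempt to compute $\varepsilon$. Case (b) uses a theorem from the preprint \cite{BB25}, together with the product theorem and the theorem of Larsen and Pink. Case (a) uses none of these.

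\section{Basic tools and preliminaries}
From now on we are in case (a) or case (b) of the Main Theorem. In both cases $\fg$ is simple, so $\Ad$ is absolutely irreducible. In case (b) we may discard finitely many primes. We thus enlarge $\Sigma$ so that $G$ is a semisimple group scheme over $\cO$.

The letters $c,C$ denote positive constants, which may change from line to line. They may depend on $K,\Sigma,G,S$ and on the degrees of the polynomials involved, but never on $\fa$. Let $\mu$ be the uniform measure on $S$, and let $w_\ell$ be a random element of law $\mu^{*\ell}$. We use the same notation for their reductions.

\subsection{Function fields}
All degrees of places and divisors are taken over $\F_p$. For a divisor $D$, let $L(D)$ be the space of functions $y$ with $y=0$ or $\operatorname{div}(y)\geq-D$. If $D$ is effective, then $\dim_{\F_p}L(D)\leq\deg D+C$, and the divisor of zeros of any nonzero $y\in L(D)$ has degree at most $\deg D$. If $x$ is non-constant, its divisors of zeros and of poles both have degree $[K:\F_p(x)]$.

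Fix an effective divisor $D_0$, supported on $\Sigma$, such that the entries of the elements of $S$ lie in $L(D_0)$. The entries of $w_\ell$ then lie in $L(\ell D_0)$.

We need a consequence of the linear version of Kneser's theorem. For subspaces $U,V$ of a field, $UV$ denotes the span of the products.

\begin{lemma}\label{le:kneser}
Let $K/F$ be a finite extension, and let $U\ni1$ be an $F$-subspace that generates $K$ as a field. Then $U^j=K$ for all $j\geq2[K:F]/\dim U$.
\end{lemma}
\begin{proof}
By \cite{HLX02,BSZ18}, any nonzero subspaces $U,V$ satisfy $\dim UV\geq\dim EU+\dim EV-\dim E$, where $E$ is the field $\{z:zUV\subseteq UV\}$. Take $V=U^{j-1}$. If $U^j\neq K$, then $E\neq K$, so $U\not\subseteq E$ and $\dim EU\geq2\dim E$. Hence $\dim U^j\geq\dim U^{j-1}+\frac12\dim U$.
\end{proof}

\subsection{Polynomials modulo an ideal}
Let $\fa$ be an ideal as in the Main Theorem, and put
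\[
R=\cO/\fa,\qquad n=\dim_{\F_p}R.
\]
The ring $R$ is a product of local principal ideal rings. Since there are finitely many primes of each degree, for fixed $C$ we have the divisor bound
\begin{equation}\label{eq:div}
\prod_{\fp^e\|\fa}C(e+1)=p^{o(n)}\qquad(n\to\infty).
\end{equation}
For $z\in R$ put $\|z\|=\dim_{\F_p}R/zR$. The kernel of multiplication by $z$ has $p^{\|z\|}$ elements, and $\|z\|\leq\|zz'\|\leq\|z\|+\|z'\|$. We think of $z$ as almost a unit when $\|z\|=o(n)$.

Let $\cP_d(K)$ and $\cP_d(R)$ be the modules of functions on $G_K$ and $G_R$ given by polynomials of degree $\leq d$ in the matrix entries. They are free, with a common basis $f_1,\dots,f_m$ of monomials. In case (a) this is because $G$ is defined over $\F_p$. In case (b) it holds for $n$ large in terms of $d$, by generic freeness.

For $F\in\cP_d(R)$ let $\|F\|=\dim_{\F_p}R/I$, where $I$ is the ideal generated by the coefficients of $F$. Left and right translations by $G(R)$ are $R$-linear automorphisms of $\cP_d(R)$, so they preserve $\|F\|$. We can always write $F=zF_0$ with $\|z\|=\|F\|$ and $\|F_0\|=0$.

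\subsection{Sumsets and approximate groups}
Let $J\geq2$. A \emph{$J$-approximate group} is a finite symmetric set $A\ni e$ such that $A^2$ is covered by $J$ left translates of $A$. It satisfies $|A^k|\leq J^{k-1}|A|$. The following facts are standard; see \cite[Ch.~2]{TV06} for (i)--(iii) and \cite[\S1.4]{Tao15} for (iv).

\begin{proposition}\label{pr:add}
In \textup{(i)--(iii)}, all sets are finite subsets of an abelian group.
\begin{enumerate}[(i)]
\item $|X-Z|\,|Y|\leq|X-Y|\,|Y-Z|$.
\item If $|X_i|\geq M/J$ and $|X_i-X_j|\leq JM$ for all $i,j\leq k$, then $|\pm X_1\pm\dots\pm X_k|\leq J^{O_k(1)}M$.
\item If $|X|,|Y|,|Z|\leq M$ and at least $M^2/J$ pairs $(x,y)\in X\times Y$ satisfy $x-y\in Z$, then there are $X'\subseteq X$ and $Y'\subseteq Y$, of size at least $J^{-O(1)}M$, with $|X'-Y'|\leq J^{O(1)}M$.
\item If $\nu$ is a symmetric probability measure on a finite group and $\|\nu*\nu\|_2\geq J^{-1}\|\nu\|_2$, then there are a $J^{O(1)}$-approximate group $A$ and an element $g$ with $|A|\leq J^{O(1)}\|\nu\|_2^{-2}$ and $\nu(gA)\geq J^{-O(1)}$.
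\end{enumerate}
\end{proposition}

\subsection{The finite groups $G(R)$}
We have $|G(R)|\leq Cp^{n\dim G}$. A representation of $G(R)$ has \emph{level} $\fa$ if it does not factor through $G(\cO/\fb)$ for any proper divisor $\fb$ of $\fa$.

\begin{lemma}\label{le:quasi}
An irreducible complex representation $\pi$ of level $\fa$ has dimension at least $p^{n-o(n)}$.
\end{lemma}
\begin{proof}
In case (b) this follows from \cite{LS74}. In case (a), suppose first that $\fa=\fp^e$. Identify the upper unitriangular group with $R$. The conjugates of its subgroup $\fp^{e-1}R$ generate the kernel of reduction modulo $\fp^{e-1}$. Hence $\pi$ contains a character $\psi$ of $R$ that is nontrivial on $\fp^{e-1}R$. Conjugating by diagonal matrices, we see that $\pi$ contains all $\psi(z^2\,\cdot)$ with $z\in R^\times$. There are $|R^\times|/2\geq|R|/3$ such characters. In general $\pi$ is a tensor product of representations of prime power level, and we apply \eqref{eq:div}.
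\end{proof}

The next two results are used only in case (b).

\begin{theorem}[{\cite[Thm.~0.5]{LP11}}]\label{th:lp}
There is a $d$, depending only on $G$, with the following property. Let $R$ be a field and $H\leq G(R)$, and suppose that no nonzero element of $\cP_d(R)$ vanishes on $H$. Then there are a finite field $\F_{q'}$ and an $\F_{q'}$-form $G'$ of the adjoint group of $G_{\overline R}$ such that the image of $H$ lies between $G'(\F_{q'})$ and its commutator subgroup.
\end{theorem}

\begin{theorem}[\cite{BGT11,PS16}]\label{th:product}
If $R$ is a field and $A$ generates $G(R)$, then $|A^3|\geq c\min\{|A|^{1+c},|G(R)|\}$.
\end{theorem}

\section{Escape from subvarieties}\label{se:escape}
In this section we show that the random walk escapes exponentially fast from subgroups, from subvarieties and from subfields. We then pass to the quotients $\cO/\fa$.

\subsection{Escape from subgroups}
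Our starting point is the following.

\begin{theorem}[{\cite[Thm.~1.1]{BB25}}]\label{th:bb}
There is a $c>0$ such that, for every $\Gamma$-set $\Omega$ in which no stabilizer is Zariski dense and every $\phi\in\ell^2(\Omega)$,
\[
\sum_{s\in S}\|s\phi-\phi\|_2^2\geq c\|\phi\|_2^2.
\]
\end{theorem}

For $G=\SL_2$ this is classical. Indeed, the stabilizers are then virtually solvable, so $\ell^2(\Omega)$ is weakly contained in the regular representation, while $\Gamma$ is non-amenable by the Tits alternative.

\begin{lemma}\label{le:subgroups}
Let $H\leq\Gamma$. Suppose that $H$ is not Zariski dense, or that $\chi(H)$ lies in a proper subfield $E$ of $K$. Then every left or right coset of $H$ contains $w_\ell$ with probability at most $e^{-c\ell}$, where $c$ does not depend on $H$.
\end{lemma}
\begin{proof}
It suffices to find a $\Gamma$-set $\Omega$ in which $H$ fixes a point and for which the inequality of Theorem~\ref{th:bb} holds with a uniform constant. Since $e\in S$, the operator $\mu$ then has norm at most $e^{-c}$ on $\ell^2(\Omega)$. This gives the bound for left cosets, and by symmetry for right cosets. If $H$ is not dense, take $\Omega=\Gamma/H$.

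Let $H$ be dense. Then $\Ad H$ contains a $K$-basis of $\End(\fg)$. As the trace form is non-degenerate, every element of $\Ad H$ has coordinates in $E$ with respect to this basis. So the $E$-span $\cD$ of $\Ad H$ is an $E$-form of the algebra $\End(\fg)$. Let $\Omega$ be the set of conjugates of $\cD$ under $\Ad\Gamma$.

\emph{No point of $\Omega$ is fixed by $\Gamma$.} The group $\Ad G$ is the Zariski closure of a subset of $\cD$, so it is defined over $E$. Hence $\cD\cap\ad\fg$ is an $E$-form of its Lie algebra $\ad\fg\simeq\fg$. If $\Ad\gamma$ normalizes $\cD$, it preserves this form, and $\chi(\gamma)\in E$. By \eqref{eq:hyp} this fails for some $\gamma\in\Gamma$.

\emph{The stabilizer of two distinct points is not dense.} Suppose that a dense subgroup $H'$ fixes $\cD_1$ and $\cD_2$. By the Skolem--Noether theorem, $\Ad H'\subseteq K^\times\cD_i^\times$, and so $\Ad[H',H']\subseteq\cD_1\cap\cD_2$. The group $[H',H']$ is dense as well. Thus $\cD_1\cap\cD_2$ contains a $K$-basis of $\End(\fg)$, which forces $\cD_1=\cD_2$.

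Now let $\phi\in\ell^2(\Omega)$ be a real unit vector, and put $\eta=\max_{s}\|s\phi-\phi\|_2$. Let $\psi$ be the restriction of $\phi\otimes\phi$ to pairs of distinct points. Then $\|s\psi-\psi\|_2\leq2\eta$, and Theorem~\ref{th:bb} gives
\[
1-\max\phi^2\leq\|\psi\|_2^2\leq C\eta^2.
\]
If $\eta$ were small, almost all the mass of $\phi$ would sit at one point. Some $s\in S$ moves this point, and we would get $\eta\geq\frac12$. Hence $\eta\geq c$.
\end{proof}

\subsection{Escape via invariance}
As in \cite[\S3]{BDH}, we intersect translates of a variety until we reach an invariant one, and we linearize first. For a probabilistic statement of this kind with uniform constants, see also \cite[Thm.~1.3]{BB25}. We shall use twice the following instance of Cauchy--Schwarz: if $u,u',w$ are independent and $u,u'$ have the same law, then
\begin{equation}\label{eq:cs}
\Prob(uw\in Z)^2\leq\Prob(w\in u^{-1}Z\cap u'^{-1}Z).
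\end{equation}

\begin{lemma}\label{le:varieties}
For every nonzero $F\in\cP_d(K)$ we have $\Prob(F(w_\ell)=0)\leq Ce^{-c\ell}$, where $c,C$ do not depend on $F$.
\end{lemma}
\begin{proof}
Let $Z(U)$ be the set of common zeros of a subspace $U\leq\cP_d(K)$. For $j\geq1$, let $b_j(\ell)$ be the supremum of $\Prob(w_\ell\in Z(U))$ over all $U$ of dimension at least $j$. This is non-increasing in $\ell$, and it vanishes for $j=\dim\cP_d(K)$.

Let $\dim U\geq j$, and let $H$ be the stabilizer of $U$ under left translation by $\Gamma$. If $H$ is dense, then $U$ is $G$-invariant and $Z(U)$ is empty. Otherwise apply \eqref{eq:cs} to $Z(U)$, with $u,u',w$ of law $\mu^{*\ell}$. Either $u'\in Hu$, or $u^{-1}Z(U)\cap u'^{-1}Z(U)$ is the zero set of a space of dimension greater than $j$. By Lemma~\ref{le:subgroups},
\[
b_j(2\ell)^2\leq e^{-c\ell}+b_{j+1}(\ell).
\]
The result follows by downward induction on $j$.
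\end{proof}

\begin{lemma}\label{le:subfields}
Let $G=\SL_2$. For every proper subfield $E$ of $K$ and every $z\in K^\times$, we have $\Prob(\tr w_\ell\in zE)\leq Ce^{-c\ell}$, where $c,C$ do not depend on $E$ or $z$.
\end{lemma}
\begin{proof}
Let $\cM$ be an $E$-form of the vector space $\mathrm{Mat}_2(K)$. If $\gamma\cM=\cM$, then $2\tr\gamma\in E$, since this is the trace of left multiplication by $\gamma$. So Lemma~\ref{le:subgroups} applies to the stabilizer of $\cM$. Two distinct $E$-forms meet in an $E$-space of dimension at most $3$, which lies in a $K$-hyperplane. By \eqref{eq:cs} and Lemma~\ref{le:varieties}, we get $\Prob(w_\ell\in\cM)\leq Ce^{-c\ell}$.

Now write $w_\ell=uw$, where $u,w$ are independent walks of lengths $\lfloor\ell/2\rfloor$ and $\lceil\ell/2\rceil$. Let $u_1,\dots,u_4$ be independent copies of $u$. By Jensen's inequality,
\[
\Prob(\tr(uw)\in zE)^4\leq\Prob(\tr(u_iw)\in zE\text{ for }i=1,\dots,4).
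\]
The $u_i$ are linearly dependent with probability at most $Ce^{-c\ell}$, by Lemma~\ref{le:varieties}. When they are linearly independent, the four conditions say that $w$ lies in a certain $E$-form $\cM$.
\end{proof}

\subsection{Escape modulo an ideal}
Let $\tau_0$ be $1$ plus the logarithm of the number of divisors of $\fa$. By \eqref{eq:div}, $\tau_0=o(n)$.

\begin{proposition}\label{pr:escape}
Let $F\in\cP_d(R)$ and $\ell\geq s\geq C\tau_0$. Then
\[
\Prob\big(\|F(w_\ell)\|>\|F\|+s\big)\leq p^{-cs}.
\]
\end{proposition}
\begin{proof}
Writing $F=zF_0$, we reduce to the case $\|F\|=0$. Let $m$ be the rank of $\cP_d(R)$, and put $\ell_0=\lfloor s/(md\deg D_0)\rfloor$. We condition on the first $\ell-\ell_0$ steps of the walk. This replaces $F$ by a translate, so we may assume that $\ell=\ell_0$.

If $\|F(w)\|>s$, then $F(w)\equiv0$ modulo a divisor $\fb$ of $\fa$ with $\deg\fb>s$. Fix $\fb$, and consider the vectors $(f_1(w),\dots,f_m(w))\in\cO^m$ for those $w\in S^{\ell_0}$ with $F(w)\equiv0\pmod\fb$. The determinant of any $m$ of them lies in $\fb$, because the coefficients of $F$ generate the unit ideal. It also lies in $L(md\ell_0D_0)$, whose nonzero elements have at most $s$ zeros. So the determinant vanishes.

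Consequently all these $w$ are zeros of one nonzero element of $\cP_d(K)$. By Lemma~\ref{le:varieties}, they have total probability at most $Ce^{-c\ell_0}$. Now sum over $\fb$.
\end{proof}

\section{Estimates for tori and traces}\label{se:tori}
In this section and in Theorem~\ref{th:large} we work along a sequence of ideals $\fa$ with $n\to\infty$. For each of them we are given a $J$-approximate group $A\subseteq G(R)$, an integer $\ell_1\geq n$ and an element $g_1\in G(R)$, such that
\begin{equation}\label{eq:standing}
J=p^{o(n)},\qquad\Prob(w_{\ell_1}\in g_1A)\geq1/J.
\end{equation}
We write $X\lesssim Y$ for $X\leq p^{o(n)}Y$. Such estimates are always uniform in the group and ring elements involved, and we tacitly take $n$ large. Fix $\tau=\tau(n)$ with
\[
\tau=o(n),\qquad\tau_0+\log J=o(\tau).
\]

\subsection{The cookbook and the fibres}
The set $A$ is its own cookbook. The next proposition applies to all translates of $F$ alike, so from any starting point most elements of $A$ lead away from the zeros of $F$.

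\begin{proposition}\label{pr:cookbook}
Fix $d$ and $k$. For all $F\in\cP_d(R)$ and $\tau\leq s\leq n$,
\[
|\{x\in A^k:\|F(x)\|>\|F\|+s\}|\leq p^{-cs}|A|.
\]
\end{proposition}
\begin{proof}
Call this set $Z$. Let $\nu$ be the law of $g_1^{-1}w_{\ell_1}$ conditioned to lie in $A$. For every $y\in G(R)$, Proposition~\ref{pr:escape} applied to a translate of $F$ gives $\nu(y^{-1}Z)\leq Jp^{-cs}$. Since $ZA^{-1}\subseteq A^{k+1}$,
\[
|Z|=\sum_{y\in A^{k+1}}\nu(y^{-1}Z)\leq J^{k+1}p^{-cs}|A|.
\]
Finally, $\log J=o(s)$.
\end{proof}

For the rest of this section, $G=\SL_2$. Over a field, a map with injective derivative has finite fibres. The following lemma is the substitute over $R$.

\begin{lemma}\label{le:fibres}
Fix a closed subscheme $Y\subseteq\mathbb{A}^m$, a morphism $\phi:Y\to\mathbb{A}^{m'}$ and a polynomial $\Delta$, all over $\F_p$. Suppose that $d\phi$ is injective on the Zariski tangent space at every $y\in Y(\overline{\F}_p)$ with $\Delta(y)\neq0$. Then every fibre of $\phi$ in $Y(R)$ has at most $p^{Cs+o(n)}$ points $y$ with $\|\Delta(y)\|\leq s$.
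\end{lemma}
\begin{proof}
Let $\Phi$ be the list of the equations of $Y$ and the components of $\phi$. By the Nullstellensatz, some power $\Delta^k$ lies in the ideal generated by the equations of $Y$ and the $m\times m$ minors of the Jacobian $D\Phi$.

Work first in $\cO/\fp^e$, and put $q=|\cO/\fp|$. We count the points $y$ of a fibre at which $\Delta$ has a given valuation $j\in\{0,\dots,e\}$. If $kj\geq e$, there are at most $q^{me}\leq q^{mkj}$ of them.

Otherwise some minor of $D\Phi(y)$ has valuation at most $kj$. Let $y'$ be a point of the fibre with $y'\equiv y\pmod{\fp^{kj+1}}$. Then $0=\Phi(y')-\Phi(y)=M(y'-y)$ for a matrix $M\equiv D\Phi(y)\pmod{\fp^{kj+1}}$. By Cramer's rule, $\fp^{kj}$ annihilates $y'-y$. So each class modulo $\fp^{kj+1}$ contains at most $q^{mkj}$ of our points. For $j\geq1$ this gives at most $q^{3mkj}$ points in all. For $j=0$, the classes that occur are isolated points of the fibre modulo $\fp$, and B\'ezout's theorem bounds their number by a constant.

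In every case the count is at most $Cq^{3mkj}$. Multiply over $\fp\mid\fa$, sum over the possible valuations, and use \eqref{eq:div}.
\end{proof}

We shall need to escape from two hypersurfaces of $G^3$. For $g\in G$ put $\bar g=g-g^{-1}\in\mathfrak{sl}_2$, and define
\[
\Delta_1(g,a,b)=\det(\bar g,\,a\bar ga^{-1},\,b\bar gb^{-1}),\qquad
\Delta_2(g,a,b)=\det(e,\,g,\,a,\,b^{-1}).
\]
The determinants are taken in $\mathfrak{sl}_2$ and in $\mathrm{Mat}_2$ respectively. Both are nonzero elements of $\F_p[G^3]$, because the adjoint and the standard representation are absolutely irreducible.

Expand $\Delta_i=\sum_{j,j'}Q_{ijj'}(g)f_j(a)f_{j'}(b)$, and choose for each $i$ one nonzero coefficient $Q_i$. Put $Q=Q_1Q_2\tr$, a nonzero element of $\F_p[G]$. We call $g\in G(R)$ \emph{regular} if $\|Q(g)\|\leq\tau$.

By Proposition~\ref{pr:cookbook}, for any $y\in G(R)$ the element $xy$ is regular for all but $o(|A|)$ elements $x\in A$. Moreover,
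\begin{equation}\label{eq:recipe}
\text{for $g$ regular and $i=1,2$, there is $a\in A$ with }\|\Delta_i(g,a,\cdot)\|\leq2\tau.
\end{equation}
Indeed, if $Q_i=Q_{ij_0j'}$, apply Proposition~\ref{pr:cookbook} to $F=\sum_jQ_{ijj'}(g)f_j$. We have $\|F\|\leq\tau$, and $F(a)$ is a coefficient of $\Delta_i(g,a,\cdot)$.

\subsection{Dimensional estimates}
Let $C(g)$ denote the centralizer of $g$ in $G(R)$.

\begin{proposition}\label{pr:torus}
If $g$ is regular, then $|A^2\cap C(g)|\lesssim|A|^{1/3}$.
\end{proposition}
\begin{proof}
Let $Y\subseteq G^6$ be the scheme of tuples $(g,a,b,t_1,t_2,t_3)$ with $t_ig=gt_i$. Put
\[
\phi=(g,a,b,\,t_1at_2bt_3),\qquad\Delta=\Delta_1(g,a,at_2b).
\]
Consider a geometric point with $\Delta\neq0$. There $g$ is not scalar, so its centralizer in $\mathfrak{sl}_2$ is the line through $\bar g$. A tangent vector in the kernel of $d\phi$ therefore has $dg=da=db=0$ and $dt_i=c_it_i\bar g$. Differentiating the product gives
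\[
c_1\bar g+c_2\,a\bar ga^{-1}+c_3\,(at_2b)\bar g(at_2b)^{-1}=0,
\]
so all the $c_i$ vanish. Hence Lemma~\ref{le:fibres} applies.

Let $T=A^2\cap C(g)$, and take $a$ as in \eqref{eq:recipe} with $i=1$. For each $t_2\in T$, Proposition~\ref{pr:cookbook} shows that $\|\Delta\|\leq3\tau$ for at least half of the $b\in A$. So one $b\in A$ works for at least half of the $t_2\in T$. We obtain $|T|^3/2$ triples whose products $t_1at_2bt_3$ lie in $A^8$, and each product arises $\lesssim1$ times. Thus $|T|^3\lesssim|A^8|\lesssim|A|$.
\end{proof}

\begin{theorem}\label{th:traces}
Let $B\subseteq R$ be the set of traces of the regular elements of $A^3$.
\begin{enumerate}[(i)]
\item $|A|\lesssim|B|^3\lesssim|A|$.
\item For regular $g\in A^2$, there are $\gtrsim|B|^2$ pairs $(b_1,b_2)\in B^2$ such that $\tr(g)b_1-b_2\in B$.
\item For fixed $\delta\in(0,1)$ and any $b_0\in R$, there are $\lesssim p^{-c\delta n}|B|$ elements $b\in B$ with $\|b-b_0\|>\delta n$.
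\end{enumerate}
\end{theorem}
\begin{proof}
A regular $g\in A^3$ has at least $|A|/|A^2\cap C(g)|$ conjugates by elements of $A$. By Proposition~\ref{pr:torus}, it follows that
\begin{equation}\label{eq:popular}
\text{each $b\in B$ is the trace of $\gtrsim|A|^{2/3}$ elements of $A^5$.}
\end{equation}
Hence $|B|\lesssim|A|^{1/3}$.

Next consider the map $(g,a,x)\mapsto(g,a,\tr x,\tr xg,\tr xa)$ on $G^3$. The tangent space of $G$ at $x$ is $\{y:\tr(yx^{-1})=0\}$, so the derivative is injective wherever $\Delta_2(g,a,x)\neq0$.

Let $g\in A^2$ be regular, and take $a$ as in \eqref{eq:recipe} with $i=2$. For at least half of the $x\in A$, we have $\|\Delta_2(g,a,x)\|\leq3\tau$ and the elements $x,xg,xg^{-1},xa$ of $A^3$ are all regular. By Lemma~\ref{le:fibres}, these $x$ give $\gtrsim|A|$ distinct triples $(\tr x,\tr xg,\tr xa)\in B^3$. This completes (i).

The same $x$ give $\gtrsim|A|/|B|\gtrsim|B|^2$ distinct pairs $(\tr x,\tr xg)$. Since $g+g^{-1}=\tr(g)e$, we have
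\[
\tr(g)\tr(x)-\tr(xg)=\tr(xg^{-1})\in B,
\]
which proves (ii).

For (iii), apply Proposition~\ref{pr:cookbook} to $F=\tr-b_0$, which has $\|F\|=0$, with $k=5$ and $s=\delta n$. Then use \eqref{eq:popular} and (i).
\end{proof}

\section{Estimates for sums of products}\label{se:sp}
This section takes place in the field $K$ and does not involve $G$. For $\Lambda\subseteq K$ containing $0$ and $1$, let $\Lambda_k$ be the set of sums of $k$ terms, each of which is $\pm$ a product of $k$ elements of $\Lambda$. These sets increase with $k$, and $\Lambda_k\subseteq L(kD)$ if $\Lambda\subseteq L(D)$.

\begin{theorem}\label{th:sp}
For all $\kappa,\delta\in(0,1)$ there is a $C_0$ with the following property. Let $D$ be an effective divisor with $\deg D\geq C_0$. Let $\Lambda\subseteq L(D)$ contain $0$ and $1$, generate the field $K$, and satisfy $|\Lambda|\geq p^{\kappa\deg D}$. Then, for every real $n'\geq C_0\deg D$, there are an effective divisor $D'$ and a set $M\subseteq\Lambda_k\cap L(D')$ such that
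\[
\deg D'\leq n',\qquad|M|\geq p^{(1-\delta)n'}.
\]
Here $k$ is bounded in terms of $\kappa$, $\delta$ and an upper bound for $n'/\deg D$.
\end{theorem}

The proof measures a set by the growth of its expansions in a suitable base, in the spirit of Garsia's entropy. We raise this quantity to its maximum by a pivoting argument, as in \cite{BKT04,GK07}, followed by a second moment computation.

\subsection{A base and a density}
Fix a place $v$ of $K$. The valuations at $v$ of the nonzero elements of $L(D)$ lie in an interval of length $\deg D$.

If the nonzero elements of $\Lambda-\Lambda$ have $s$ distinct valuations, then $|\Lambda|\leq p^{s\deg v}$. To see this, split $\Lambda$ into at most $p^{\deg v}$ classes according to the smallest of these valuations, and use induction. Hence, for $\deg D$ large, some nonzero $y\in\Lambda-\Lambda$ has $|v(y)|\geq\kappa\deg D/(3\deg v)$.

Fix an integer $j>3\deg v/\kappa$, and put $x=y^j\in\Lambda_{2^j}$. Then $|v(x)|>\deg D$. Let $P$ be the divisor of poles of $x$, and let $h=\deg P=[K:\F_p(x)]$. We have
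\[
P\leq jD,\qquad\deg D<h\leq j\deg D.
\]
For $y_i\in L(D)$, the nonzero terms $x^iy_i$ have distinct valuations. Therefore
\begin{equation}\label{eq:indep}
\textstyle\sum_ix^iy_i=0\text{ with }y_i\in L(D)\quad\Longrightarrow\quad\text{all }y_i=0.
\end{equation}

For a finite nonempty set $M\subseteq K$, define
\[
M[m]=M+xM+\dots+x^{m-1}M,\qquad\sigma(M)=\lim_{m\to\infty}\frac{\log_p|M[m]|}{mh}.
\]
By subadditivity, the limit exists and
\begin{equation}\label{eq:lower}
\log_p|M[m]|\geq\sigma(M)\,mh\qquad\text{for all }m.
\end{equation}
The function $\sigma$ is monotone, and it is invariant under $M\mapsto zM+z'$ for $z\neq0$. If $M\subseteq L(D')$, then $M[m]\subseteq L(D'+mP)$, so $\sigma\leq1$. By \eqref{eq:indep}, $\sigma(\Lambda)\geq\kappa/j$.

\begin{lemma}\label{le:sigma}
If $D'$ is effective and $M\subseteq L(D')$, then $\log_p|M|\leq\sigma(M)(\deg D'+h)$.
\end{lemma}
\begin{proof}
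Let $m=\lfloor\deg D'/h\rfloor+1$, and let $Z$ be the divisor of zeros of $x$. If $\sum_{i\geq0}x^{im}y_i=0$ with $y_i\in L(D')$, then $y_0\in L(D'-mZ)=\{0\}$. By induction all the $y_i$ vanish. So $|M[mk]|\geq|M|^k$ for every $k$, and $\log_p|M|\leq\sigma(M)mh$.
\end{proof}

\begin{lemma}\label{le:span}
There is a $j_0$, depending only on $\kappa$, with the following property. For every $m$, let $V_m$ be the $\F_p$-span of the elements $x^iu$, where $0\leq i<m$ and $u$ is a product of $j_0$ elements of $\Lambda$. Then $V_m\subseteq L(j_0D+mP)$ and $\dim V_m\geq mh$.
\end{lemma}
\begin{proof}
By \eqref{eq:indep}, the span of $\Lambda$ over $\F_p(x)$ has dimension at least $\log_p|\Lambda|\geq\kappa h/j$. By Lemma~\ref{le:kneser}, the products of $j_0=\lceil2j/\kappa\rceil$ elements of $\Lambda$ include a basis of $K$ over $\F_p(x)$. This basis has $h$ elements.
\end{proof}

\subsection{Proof of Theorem~\ref{th:sp}}
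It is enough to find $k$, depending only on $\kappa$ and $\delta$, such that $\sigma(\Lambda_k)\geq1-\delta/2$ whenever $\deg D$ is large. Indeed, we then take
\[
m=\lfloor(n'-k\deg D)/h\rfloor,\qquad M=\Lambda_k[m],\qquad D'=kD+mP.
\]
For $C_0$ large we have $mh\geq(1-\delta/2)n'$, and \eqref{eq:lower} gives the bound on $|M|$. Also $m\leq n'/\deg D$, so boundedly many operations produce $M$ from $\Lambda$.

Suppose that there is no such $k$. Then there is a sequence of pairs $(D,\Lambda)$, with $\deg D\to\infty$, along which every limit $\alpha_k=\lim\sigma(\Lambda_k)$ exists and
\[
0<\alpha:=\sup_k\alpha_k<1.
\]
Below, $o(1)$ and ``eventually'' refer to this sequence, with all integer parameters fixed. Let $\cF_k$ be the set of fractions $a/b$ with $a,b\in\Lambda_k$ and $b\neq0$. Multiplying by $b$ does not change $\sigma$. Hence, for every $k$,
\begin{equation}\label{eq:ceiling}
\sigma(\Lambda_k+\xi\Lambda_k)\leq\alpha+o(1)\qquad\text{uniformly for }\xi\in\cF_k.
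\end{equation}

\emph{Step 1. For every $i$ there is a $k_1$ such that, for every $k$, eventually $\cF_k\cap L(iD)\subseteq\cF_{k_1}$.}

Choose $k_0$ with $\alpha_{k_0}>3\alpha/4$. Put $m=5(k_0+i+1)$ and $M=\Lambda_{k_0}[m]$, and choose $k_1$ so that $M-M\subseteq\Lambda_{k_1}$. If $\xi\in L(iD)$ is not in $\cF_{k_1}$, then the sums $a+\xi b$ with $a,b\in M$ are all distinct. They lie in $L((k_0+i)D+mP)$. By Lemma~\ref{le:sigma} and \eqref{eq:lower}, eventually
\[
\sigma(M+\xi M)\geq\frac{2m\,\sigma(\Lambda_{k_0})}{m+k_0+i+1}\geq\frac54\alpha.
\]
By \eqref{eq:ceiling}, such a $\xi$ cannot lie in $\cF_k$.

\emph{Step 2. For every $m$ there is a $k_1$ such that eventually $V_m\subseteq\cF_{k_1}$.}

Apply Step 1 with $i=j_0+jm$, so that $V_m\subseteq L(iD)$. The sum of two elements of $\cF_{k_1}$ lies in $\cF_k$ for some $k$ depending only on $k_1$. So eventually $\cF_{k_1}\cap L(iD)$ is closed under addition, and is an $\F_p$-vector space. By Step 1 again, it contains the generators of $V_m$.

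\emph{Step 3. A random element of $V_m$ increases the density.}

Fix $k_0$ and $m$, and put $M=\Lambda_{k_0}[m]$ and $M'=\Lambda_{k_0}[2m]$. For $a\in M'$ and distinct $b,b'\in M$, let
\[
W=\{\xi\in V_m:a+\xi(b-b')\in M'\}.
\]
An affine image of $W$ lies in $M'$, so $\sigma(W)\leq\alpha+o(1)$. By Lemmas~\ref{le:sigma} and~\ref{le:span}, $|W|/|V_m|\leq\theta$, where
\[
\log_p\theta=\big((\alpha+o(1))(m+j_0+1)-m\big)h.
\]
For $\xi$ uniform in $V_m$, the expected number of solutions of $a+\xi b=a'+\xi b'$ with $a,a'\in M'$ and $b,b'\in M$ is therefore at most $|M'||M|(1+\theta|M|)$. By Cauchy--Schwarz, some $\xi\in V_m$ satisfies
\[
|M'+\xi M|\geq\tfrac12|M'|\min\{|M|,\theta^{-1}\}.
\]
On the other hand, $M'+\xi M\subseteq L((k_0+j_0)D+2mP)$, and $\sigma(M'+\xi M)\leq\alpha+o(1)$ by Step 2 and \eqref{eq:ceiling}. Apply Lemma~\ref{le:sigma} and \eqref{eq:lower}, divide by $h$, and pass to the limit. We obtain
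\[
2m\alpha_{k_0}+\min\{m\alpha_{k_0},\,m-\alpha(m+j_0+1)\}\leq\alpha(2m+k_0+j_0+1).
\]
Now divide by $m$, let $m\to\infty$, and then let $k_0\to\infty$. This gives $\min\{\alpha,1-\alpha\}\leq0$, a contradiction.\qed

\section{Spectral gap}\label{se:gap}
We now combine the previous sections. The main step is the following.

\begin{theorem}\label{th:large}
Assume \eqref{eq:standing}. Then $|A|\gtrsim p^{n\dim G}$.
\end{theorem}

\begin{proof}
We shall use words of length $2\ell$, where $\ell=\lfloor\eta n\rfloor$ and $\eta\in(0,1)$ is a small constant. Conditioning on the first $\ell_1-\ell$ steps in \eqref{eq:standing}, we find $y$ with $\Prob(w_\ell\in yA)\geq1/J$. As $\mu$ is symmetric, the set
\[
T_0=\{\gamma\in S^{2\ell}:\gamma\bmod\fa\in A^2\}
\]
satisfies $\mu^{*2\ell}(T_0)\geq J^{-2}$. In each case below we apply Theorem~\ref{th:sp} with a value of $\kappa$ that does not depend on $\eta$, and with $\deg D\leq C\ell$ and $n'\geq n/2$. We may therefore choose $\eta$ so small that $n'\geq C_0\deg D$. The resulting $k$ is bounded as $n\to\infty$.

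\smallskip
\emph{Case} (a). Fix $\delta\in(0,\frac12)$, and let $B$ be as in Theorem~\ref{th:traces}. By part (i) of that theorem, it suffices to prove that $|B|\gtrsim p^{(1-3\delta)n}$.

For $X,Y\subseteq R$, write $X\sim Y$ if $|X|,|Y|\gtrsim|B|$ and $|X-Y|\lesssim|B|$. This relation is symmetric, and it is transitive by Proposition~\ref{pr:add}(i). It passes to subsets of size $\gtrsim|B|$. If $\|z\|=o(n)$, then $X\sim Y$ is equivalent to $zX\sim zY$.

Let $T_1$ be the set of elements of $T_0$ with regular reduction. By Proposition~\ref{pr:escape}, $\mu^{*2\ell}(T_1)\geq J^{-2}-p^{-c\tau}\gtrsim1$. For $\gamma\in T_1$ put $\xi_\gamma=\tr\gamma$, so that $\|\xi_\gamma\|\leq\tau$. By Theorem~\ref{th:traces}(ii) and Proposition~\ref{pr:add}(iii), there are $X_\gamma,Y_\gamma\subseteq B$ with $\xi_\gamma X_\gamma\sim Y_\gamma$.

We make these sets independent of $\gamma$ by an argument of Bourgain \cite{Bou09}. Draw $\gamma,\gamma_0$ independently from $\mu^{*2\ell}$ conditioned on $T_1$. By Cauchy--Schwarz, the expected size of $(X_\gamma\times Y_\gamma)\cap(X_{\gamma_0}\times Y_{\gamma_0})$ is $\gtrsim|B|^2$. Hence there are $\gamma_0$ and a set $T\subseteq T_1$ containing $\gamma_0$ such that $\mu^{*2\ell}(T)\gtrsim1$ and
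\[
|X_\gamma\cap X_{\gamma_0}|,\ |Y_\gamma\cap Y_{\gamma_0}|\gtrsim|B|\qquad\text{for all }\gamma\in T.
\]
Write $X=X_{\gamma_0}$, $Y=Y_{\gamma_0}$ and $\xi=\xi_{\gamma_0}$. From $\xi X\sim Y$ we get $X\sim X$. Then, for $\gamma\in T$,
\[
\xi_\gamma X\sim\xi_\gamma(X\cap X_\gamma)\sim Y\cap Y_\gamma\sim\xi X.
\]
By induction, $\xi_{\gamma_1}\cdots\xi_{\gamma_k}X\sim\xi^kX$ for fixed $k$ and all $\gamma_1,\dots,\gamma_k\in T$.

Define $\Lambda=\{\xi_\gamma/\xi:\gamma\in T\}\cup\{0\}\subseteq K$. Then $\xi^k\Lambda_k\subseteq\cO$, and Proposition~\ref{pr:add}(ii) gives
\begin{equation}\label{eq:mult}
|\xi^kX+\zeta X|\lesssim|B|\qquad\text{for all }\zeta\in\xi^k\Lambda_k.
\end{equation}

The set $\Lambda$ contains $0$ and $1$. It lies in $L(D)$, where $D=2\ell D_0+\operatorname{div}(\xi)$ is effective of degree $2\ell\deg D_0$. Since $\mu^{*2\ell}(T)\gtrsim1$, Lemma~\ref{le:varieties} shows that $|\Lambda|\geq p^{c\ell}$, and Lemma~\ref{le:subfields} shows that $\Lambda$ generates $K$. Apply Theorem~\ref{th:sp} with $n'=(1-\delta)n$. We obtain $M\subseteq\Lambda_k\cap L(D')$ with $\deg D'\leq(1-\delta)n$ and $|M|\geq p^{(1-2\delta)n}$.

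The set $\xi^kM$ injects into $R$. Indeed, if $y,y'\in M$ are distinct and $\xi^k(y-y')\in\fa$, then the zeros of $y-y'$ have degree at least $n-\|\xi^k\|>\deg D'$, which is impossible. Let $Z\subseteq R$ be the image of $\xi^kM$.

Let $\zeta\in Z$. By \eqref{eq:mult} and Cauchy--Schwarz, the equation $\xi^k(x_1-x_2)=\zeta(x_3-x_4)$ has $\gtrsim|B|^3$ solutions in $X$. Each pair $(x_3,x_4)$ occurs in $\lesssim|B|$ of them. So $\gtrsim|B|^2$ pairs satisfy
\[
\zeta(x_3-x_4)\in\xi^k(X-X).
\]
By Theorem~\ref{th:traces}(iii), this remains true if we also require $\|x_3-x_4\|\leq\delta n$. Averaging over $\zeta$, we find one $z\in R$ with $\|z\|\leq\delta n$ such that $\zeta z\in\xi^k(X-X)$ for $\gtrsim|Z|$ elements $\zeta\in Z$. Therefore
\[
p^{(1-2\delta)n}\leq|Z|\lesssim p^{\delta n}|X-X|\lesssim p^{\delta n}|B|,
\]
as required.

\smallskip
\emph{Case} (b). Here $R$ is a field. We first show that $H=\langle A\rangle$ is all of $G(R)$.

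Let $\Lambda=\chi(T_0^3)\cup\{0,1\}$, a subset of $L(C\ell D_0)$ for a suitable integer $C$, after enlarging $D_0$ if necessary. By Lemma~\ref{le:varieties}, $|\Lambda|\geq p^{c\ell}$, and $\Ad T_0$ contains a basis $(u_i)$ of $\End(\fg)$.

Let $E$ be the field generated by $\Lambda$. Since the trace form is non-degenerate, the $E$-span of the $u_i$ contains $\Ad T_0$ and all the products $u_iu_j$. It thus contains $\Ad\langle T_0\rangle$, and so $\chi(\langle T_0\rangle)\subseteq E$. By Lemma~\ref{le:subgroups}, $E=K$.

Theorem~\ref{th:sp}, with $\delta=\frac1{10}$ and $n'=\frac9{10}n$, now gives more than $p^{n/2}$ elements of $\Lambda_k$ that are distinct modulo $\fa$. They lie in the subfield of $R$ generated by $\chi(H)$. Hence this subfield is $R$.

By Proposition~\ref{pr:cookbook} with $s=n/2$, no nonzero element of $\cP_d(R)$ vanishes on $A$, so Theorem~\ref{th:lp} applies to $H$. We get $\chi(H)\subseteq\F_{q'}$, whence $q'\geq p^n$ and $|H|\geq cq'^{\dim G}\geq c|G(R)|$. By Lemma~\ref{le:quasi}, $G(R)$ has no proper subgroup of bounded index. Thus $H=G(R)$.

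Finally, Proposition~\ref{pr:cookbook}, applied with $s=n/2$ to a nonzero function vanishing at $e$, gives $|A|\geq p^{cn}$. Since $|A^3|\lesssim|A|$, Theorem~\ref{th:product} yields $|A|\gtrsim|G(R)|\gtrsim p^{n\dim G}$.
\end{proof}

\subsection{Proof of Main Theorem}
What remains is the argument of \cite{BG08a}. By Theorem~\ref{th:large}, there is a $\beta>0$ such that, for $n$ large, every $p^{\beta n}$-approximate group $A\subseteq G(R)$ with $\Prob(w_{\ell_1}\in g_1A)\geq p^{-\beta n}$, for some $\ell_1\geq n$ and some $g_1$, satisfies
\[
|A|\geq p^{(\dim G-1/4)n}.
\]
Let $\beta'>0$ be a small enough multiple of $\min\{\beta,1\}$. On $G(R)$, the norms $\|\mu^{*\ell}\|_2$ lie between $|G(R)|^{-1/2}$ and $1$. So there is an $\ell_1=2^in$, with $0\leq i\leq C/\beta'$, such that
\[
\|\mu^{*2\ell_1}\|_2\geq p^{-\beta'n}\|\mu^{*\ell_1}\|_2.
\]
Proposition~\ref{pr:add}(iv) then provides a set $A$ as above with $|A|\leq p^{n/4}\|\mu^{*\ell_1}\|_2^{-2}$. Hence $\|\mu^{*\ell_1}\|_2^2\leq p^{-(\dim G-1/2)n}$.

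Let $\pi$ be an irreducible unitary representation of $G(R)$ of level $\fa$. By Plancherel's formula,
\[
\dim\pi\cdot\|\pi(\mu)\|^{2\ell_1}\leq|G(R)|\,\|\mu^{*\ell_1}\|_2^2\leq Cp^{n/2}.
\]
By Lemma~\ref{le:quasi}, $\|\pi(\mu)\|^{2\ell_1}\leq p^{-n/4}$ for $n$ large. Since $\ell_1\leq Cn$, we conclude that $\|\pi(\mu)\|\leq1-c$ whenever the level of $\pi$ has large enough degree.

Now let $\fa$ be any ideal allowed in the Main Theorem. As a representation of $\Gamma$, the space $\ell^2(\Gamma_\fa)$ embeds in $\ell^2(G(\cO/\fa))$. The latter is a sum of irreducible representations whose levels divide $\fa$. Only finitely many irreducible representations have a level of bounded degree, and they contribute finitely many eigenvalues of $\mu$. So all the eigenvalues of $\mu$ on $\ell^2(\Gamma_\fa)$ lie in $[-1,1-\varepsilon]\cup\{1\}$, with $\varepsilon>0$ independent of $\fa$. The eigenvalue $1$ is simple, because $S$ generates $\Gamma_\fa$. This proves the Main Theorem.\qed

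\end{document}
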